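\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
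\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\uCM}{\underline{CM}}

\title[Classification of Representation-Finite Orders]{Classification of Representation-Finite Orders in Residue Characteristic Different from $2$, $3$ and $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the representation-finite orders, Gorenstein or not, over a complete discrete valuation ring $R$ with perfect residue field of characteristic different from $2$, $3$ and $5$. This includes $R=\ZZ_p$ for $p\ge7$. Up to Morita equivalence, such an order is obtained from the completed mesh algebra of its Auslander-Reiten quiver by identifying a prime element of $R$ with a central element. The main step in mixed characteristic is to lift the centre of the mesh algebra to the Witt vectors.
\end{abstract}

\maketitle

\section{Introduction}

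Let $R$ be a complete discrete valuation ring with prime element $\pi$ and perfect residue field $k$. An $R$-order is \emph{representation-finite} if its indecomposable Cohen-Macaulay modules fall into finitely many isomorphism classes. Finding all such orders is an old problem of integral representation theory. It has been solved for rings of special shapes: commutative orders \cite{DR,GKn,Jac}, local orders \cite{DK,HN}, tiled orders \cite{ZK} and B\"ackstr\"om orders \cite{RR}. A second line of work concerns Auslander-Reiten quivers. Wiedemann \cite{Wie} described those of Gorenstein orders by Dynkin diagrams, groups and configurations, and Luo \cite{Luo} simplified this description and listed the configurations. For arbitrary orders, Iyama \cite{I3} characterized the finite Auslander-Reiten quivers combinatorially (see also \cite{Rum}).

Knowing which quivers occur leaves open which orders have a given quiver. For representation-finite algebras over an algebraically closed field of characteristic not $2$, the quiver determines the Morita equivalence class \cite{BG,BGRS}. This cannot hold literally for orders, since the rings of integers of all totally ramified extensions of $\mathbb{Q}_p$ have the same Auslander-Reiten quiver. In this paper we show that the missing datum is a single central element.

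We call a finite translation quiver $Q$ \emph{admissible} if it satisfies three numerical conditions (Definition \ref{def:adm}). A \emph{$k$-form} of $Q$ is a basic graded $k$-algebra $M$ which becomes Morita equivalent to the mesh algebra of $Q$ over $\bar k$ (Definition \ref{def:form}). It lifts to a graded $R$-algebra $M_R$. We write $\wh M$ and $\wh M_R$ for the completions with respect to the grading, and $e$ for the idempotent of the projective vertices. A \emph{parameter} is a central element $z\in\wh M_R$ with no term of degree zero, whose reduction $\bar z$ modulo $\pi$ satisfies $\dim_k\wh M/\bar z\wh M<\infty$. We put
$$\Gamma(M,z):=\wh M_R/(\pi-z),\qquad \Lambda(M,z):=e\,\Gamma(M,z)\,e.$$

\begin{theorem}[{Theorem \ref{thm:main}}]\label{thm:intro}
Assume that $\chr k\ne2,3,5$.
\begin{itemize}
\item[(1)] If $M$ is a $k$-form of an admissible quiver and $z$ is a parameter, then $\Lambda(M,z)$ is a basic representation-finite $R$-order with Auslander order $\Gamma(M,z)$.
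\item[(2)] Every representation-finite $R$-order is Morita equivalent to some $\Lambda(M,z)$.
\item[(3)] The order determines $M$. Two parameters $z,z'$ give isomorphic $R$-orders if and only if an $R$-algebra automorphism of $\wh M_R$ maps the ideal $(\pi-z)$ onto $(\pi-z')$.
\end{itemize}
\end{theorem}

Over an algebraically closed field, the only form of $Q$ is its mesh algebra $k(Q)$. Over a finite field the forms are also combinatorial, which settles the classical case of $p$-adic orders for $p\ge7$.

\begin{theorem}[{Theorem \ref{thm:finite}}]
Let $k$ be finite of characteristic at least $7$. The basic representation-finite $R$-orders are exactly the orders attached to the triples $(Q,\varphi,z)$, where $Q$ is an admissible quiver, $\varphi$ is an automorphism of $Q$ and $z$ is a parameter. The order determines the pair $(Q,\varphi)$ up to isomorphism.
\end{theorem}

In equal characteristic the parameter only records the action of $R$, and we obtain the analogue for orders of the standardness theorem for algebras.

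\begin{theorem}[{Theorem \ref{thm:equal}}]
Let $k$ be algebraically closed with $\chr k\neq2,3,5$. Then $Q\mapsto e\,\wh{k(Q)}\,e$ is a bijection from the isomorphism classes of admissible quivers to the $k$-algebra isomorphism classes of basic representation-finite $k[[\pi]]$-orders. Its inverse takes an order to its Auslander-Reiten quiver.
\end{theorem}

Theorem \ref{thm:intro} fails in each of the characteristics $2$, $3$ and $5$ (Example \ref{ex:bad}), and we do not classify the orders there. As for finite dimensional algebras, the quivers are specified by a criterion and not by a list. Our criterion is a variant of Iyama's \cite{I3}; what is new here is the determination of the orders.

The proof of Theorem \ref{thm:intro} has two main parts.
\begin{itemize}
\item[(A)] We show that irreducible morphisms can be chosen so that the mesh relations hold exactly. This gives a surjection from $\wh M_R$ to the Auslander order.
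\item[(B)] We show that every central element of $M$ lifts to a central element of $M_R$. This allows us to expand $\pi$ as a series $z$ of central elements.
\end{itemize}
The obstruction in (A) is a second Hochschild cohomology group. For algebras, the relation between such groups and the stable category was studied by Buchweitz \cite{Buc}, and deformed mesh relations were studied in \cite{BES}. We reduce the vanishing we need to theorems of Malkin, Ostrik and Vybornov \cite{MOV} and of Demonet \cite{Dem}. In (B), the centre is defined by linear equations, and we must show that their rank does not drop modulo $p$. We use representation-finiteness to determine the shape of these equations.

Section \ref{s:pre} collects definitions and known facts. Section \ref{s:rigid} contains (A). Section \ref{s:graded} studies graded lattices, and Section \ref{s:centre} uses them to prove (B). The classification is proved in Section \ref{s:class}. The last section treats special base rings and the excluded characteristics.

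\section{Preliminaries}\label{s:pre}

In this section we fix notation and state the results on radical layers which we use. Paths and morphisms of modules are composed from left to right. Modules are left modules unless stated otherwise, and $Z(-)$ denotes the centre. We write $K$ for the field of fractions of $R$, and $\breve R$ for the completion of the maximal unramified extension of $R$. The ring $\breve R$ is faithfully flat over $R$ and has residue field $\bar k$.

\subsection{Translation quivers and mesh algebras}

A \emph{translation quiver} $Q$ is a locally finite quiver without multiple arrows, together with sets $Q^p$ and $Q^i$ of \emph{projective} and \emph{injective} vertices and a bijection $\tau:Q_0\smallsetminus Q^p\to Q_0\smallsetminus Q^i$. For $x\notin Q^p$, we require that there is an arrow $a:y\to x$ if and only if there is an arrow $\sigma a:\tau x\to y$. Loops are allowed. Deleting the projective vertices gives a translation quiver $\underline Q$.

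Let $Q$ be finite and $A$ a commutative ring. The \emph{mesh algebra} $A(Q)$ is the quotient of the path algebra by the elements $m_x=\sum_{a:y\to x}(\sigma a)a$ for $x\notin Q^p$. It is graded by path length. Put $e=\sum_{x\in Q^p}e_x$, so that $A(Q)/(e)=A(\underline Q)$. For $M=A(Q)$, multiplication by arrows gives complexes
\begin{gather}
0\to Me_{\tau x}\to\bigoplus_{y\to x}Me_y\to Me_x\to S_x\to0,\label{eq:left}\\
0\to e_{\tau^{-1}x}M\to\bigoplus_{x\to y}e_yM\to e_xM\to S'_x\to0.\label{eq:right}
\end{gather}
Here $S_x$ and $S'_x$ are copies of $A$, and the first term is omitted when the translate is undefined. These complexes are exact, except possibly at $Me_{\tau x}$ and $e_{\tau^{-1}x}M$.

Define endomorphisms of $\ZZ Q_0$ by $\theta x=\sum_{y\to x}y$ and by $\tau$, where $\tau x=0$ for $x\in Q^p$. For a vertex $x$, put
$$\theta_0(x)=x,\qquad\theta_1(x)=\theta x,\qquad\theta_n(x)=\bigl(\theta\theta_{n-1}(x)-\tau\theta_{n-2}(x)\bigr)_+,$$
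where $(-)_+$ replaces the negative coefficients by zero.

\begin{theorem}[{\cite[4.1, 7.1, 8.4]{I1}}]\label{thm:ladder}
If $A$ is a field, then $\dim e_yA(Q)_ne_x$ is the coefficient of $y$ in $\theta_n(x)$.
\end{theorem}

\begin{definition}\label{def:adm}
A finite translation quiver $Q$ is \emph{admissible} if both $Q$ and its opposite satisfy the following conditions.
\begin{itemize}
\item[(A1)] $\theta_n(x)=\theta\theta_{n-1}(x)-\tau\theta_{n-2}(x)$ for all $x\in Q_0$ and $n\ge2$.
\item[(A2)] The set $\{\theta_n(x)\mid x\in Q_0,\ n\ge0\}$ is finite and does not contain $0$.
\item[(A3)] The maps $\theta_n$ of the quiver $\underline Q$ vanish for large $n$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:free}
Let $Q$ be admissible and $A$ a field or a discrete valuation ring. Then each $A(Q)_n$ is free over $A$, and \eqref{eq:left} and \eqref{eq:right} are exact.
\end{lemma}
\begin{proof}
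Over a field, exactness follows by counting dimensions with (A1) and Theorem \ref{thm:ladder}. Over a discrete valuation ring we use induction on $n$. In degree $n$, the first map of each complex is a map of free modules which is injective over the residue field. It is therefore split injective, and its cokernel is free.
\end{proof}

\begin{definition}\label{def:form}
A \emph{$k$-form} of an admissible quiver $Q$ is a graded $k$-algebra $M=\bigoplus_{n\ge0}M_n$ with the following properties. The algebra $D=M_0$ is a finite product of finite dimensional division algebras, and $f(\bar k\otimes M)f\cong\bar k(Q)$ as graded algebras for some idempotent $f$ generating $\bar k\otimes D$ as an ideal.
\end{definition}

A form is the quotient $\mathsf T_D(E)/(I)$ of the tensor algebra of $E=M_1$ by a subbimodule $I\subset E\otimes_DE$. Since $k$ is perfect, $D$ lifts to an $R$-order $D_R$ which is separable over $R$. The bimodule $E$ lifts to a projective $D_R$-bimodule $E_R$, and $I$ lifts to a direct summand $I_R$ of $E_R\otimes_{D_R}E_R$. We fix such lifts and put
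$$M_R=\mathsf T_{D_R}(E_R)/(I_R).$$
Our results hold for any choice. For $M=k(Q)$ one may take $M_R=R(Q)$. We denote by $e$ the central idempotent of $D$, or of $D_R$, belonging to the graded simple $M$-modules of projective dimension at most one. By Lemma \ref{lem:free}, this agrees with the earlier notation.

\subsection{Cohen-Macaulay modules}

An \emph{$R$-order} $\Lambda$ is an $R$-algebra which is free of finite rank over $R$, and $\CM\Lambda$ is the category of $\Lambda$-modules with the same property. Its quotient by the projective modules is $\uCM\Lambda$. Suppose that $\Lambda$ is representation-finite. Then $K\otimes\Lambda$ is semisimple and $\CM\Lambda$ has almost split sequences \cite{Aus}. Let $T$ be the sum of the indecomposable objects, one from each isomorphism class. We call $\Gamma=\End_\Lambda(T)$ the \emph{Auslander order}, and we write $\gr\Gamma$ for the graded ring of its radical filtration. The projective summands of $T$ correspond to the simple $\Gamma$-modules of projective dimension one. Hence $\Gamma$ determines the basic order of $\Lambda$.

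\begin{theorem}[{\cite{IT}, \cite[4.1, 4.2, 7.1]{I1}}]\label{thm:layers}
Let $\Lambda$ be representation-finite and $X\in\CM\Lambda$ indecomposable.
\begin{itemize}
\item[(1)] Let $\theta X\to X$ be minimal right almost split, with kernel $\tau X$. Then
$$0\to\rad^{n-2}(-,\tau X)\to\rad^{n-1}(-,\theta X)\to\rad^n(-,X)\to0$$
is exact for $n\ge1$, where $\rad^j=\Hom$ for $j\le0$. The dual statement also holds.
\item[(2)] The functor $\rad^n_{\uCM\Lambda}(-,X)$ is zero if and only if $\theta_n(X)=0$ in the Auslander-Reiten quiver with its projective vertices deleted.
\end{itemize}
\end{theorem}

\begin{proposition}\label{pro:adm}
Let $k$ be algebraically closed and $\Lambda$ representation-finite. Its Auslander-Reiten quiver $Q$ has no multiple arrows and is admissible. The ring $\gr\Gamma$ is the quotient of the path algebra of $Q$ by relations $\sum_{a:y\to x}c_a(\sigma a)a$, one for each $x\notin Q^p$, with $c_a\in k^\times$.
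\end{proposition}
\begin{proof}
Suppose that there is a multiple arrow $x_0\to x_1$. Extend it in both directions, as far as possible, to a sequence with $x_{j-1}=\tau x_{j+1}$. Consecutive members are joined by multiple arrows. Let $r_j$ be the $R$-rank of $x_j$, and put $r_j=0$ if $x_j$ is undefined. The almost split maps give $r_{j-1}+r_{j+1}\ge2r_j$ whenever $x_j$ is defined. Starting from a maximal $r_j$, we see that all $x_j$ are defined and have the same rank. Thus no $x_j$ is projective and $\theta x_{j+1}=x_j^{\oplus2}$. Every morphism $\Lambda\to x_0$ then lies in all powers of the radical and is zero, a contradiction.

Irreducible morphisms generate $\gr\Gamma$. By Theorem \ref{thm:layers} (1), its simple modules have resolutions of the shapes \eqref{eq:left} and \eqref{eq:right}, up to non-zero scalars. This gives the presentation. It also gives (A1), and shows that $\theta_n(x)$ is the dimension vector of $(\gr\Gamma)_ne_x$. This space is non-zero by Nakayama's lemma, and its dimension is at most the rank of $\Gamma$. Hence (A2) holds. The stable endomorphism ring of $T$ has finite length, so (A3) follows from Theorem \ref{thm:layers} (2). The opposite quiver belongs to $\Lambda^{\mathrm{op}}$.
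\end{proof}

The next lemma recognizes additive generators and allows us to pass to $\breve R$.

\begin{lemma}\label{lem:crit}
Let $\Lambda$ be an $R$-order, $T\in\CM\Lambda$ with $\Lambda\in\add T$, and $\Gamma=\End_\Lambda(T)$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\CM\Lambda=\add T$.
\item[(b)] There is a morphism $u:T\to T_1$ in $\add T$ such that $u\Hom(T_1,T)=\rad\Gamma$ and such that the cokernel of $u$ modulo torsion belongs to $\add T$.
\item[(c)] $\CM(\breve R\otimes\Lambda)=\add(\breve R\otimes T)$.
\end{itemize}
\end{lemma}
\begin{proof}
Generators of the right ideal $\rad\Gamma$ show that (a) implies (b). Assume (b), and let $T_2$ be the cokernel modulo torsion. For $Y\in\CM\Lambda$ the sequence
$$0\to\Hom(T_2,Y)\to\Hom(T_1,Y)\to\Hom(T,Y)$$
is exact. For $Y=T$ it is a projective resolution of $\Gamma/\rad\Gamma$, and in general it is the tensor product of this resolution with $\Hom(T,Y)$. Hence $\Tor_1^\Gamma(\Gamma/\rad\Gamma,\Hom(T,Y))=0$ and $\Hom(T,Y)$ is projective. Since $T$ is a generator, this means that $Y\in\add T$.

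As $k$ is perfect, $\rad(\breve R\otimes\Gamma)=\breve R\otimes\rad\Gamma$. So (b) passes to $\breve R$ and implies (c). Finally, (c) implies (a) because projectivity of $\Hom(T,Y)$ descends along a faithfully flat extension.
\end{proof}

\section{Rigidity of mesh relations}\label{s:rigid}

In this section we show that every higher order error in the mesh relations can be removed by changing the arrows. For a quadratic algebra $M=\mathsf T_D(E)/(I)$ and $m\ge2$, consider the map between spaces of bimodule morphisms
$$\delta_m:\Hom(E,M_{m-1})\to\Hom(I,M_m),\qquad h\mapsto(h\otimes1+1\otimes h)|_I.$$
For a mesh algebra, $\delta_m(h)$ sends $m_x$ to $\sum_{a:y\to x}\bigl(h(\sigma a)\,a+(\sigma a)\,h(a)\bigr)$.

\begin{theorem}\label{thm:rigid}
Let $Q$ be admissible.
\begin{itemize}
\item[(1)] The map $\delta_2$ is surjective for $\ZZ(Q)$.
\item[(2)] If $\chr k\neq2,3,5$, then $\delta_m$ is surjective for every $k$-form of $Q$ and every $m\ge2$.
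\end{itemize}
\end{theorem}

We need the following consequence of two known results. For a Dynkin diagram $\Delta$, let $\Pi=k(\ZZ\Delta/\langle\tau\rangle)$. This is the preprojective algebra of a bipartite orientation of $\Delta$.

\begin{lemma}\label{lem:trace}
Let $k$ be algebraically closed with $\chr k\ne2,3,5$, and let $\rho$ be an automorphism of $\Delta$ preserving the two classes of its bipartition. Then every trace on $B=\Pi\rtimes\langle\rho\rangle$ vanishes on $\rad B$.
\end{lemma}
\begin{proof}
The group $\langle\rho\rangle$ has order at most $3$ and fixes the preprojective relation. By \cite[Theorem 2]{Dem}, $B$ is Morita equivalent to the preprojective algebra $\Pi'$ of some quiver. This quiver is a union of Dynkin quivers, because $B$ is finite dimensional. By \cite[Section 1.4]{MOV}, in our characteristic $\Pi'$ is spanned by its commutators and its paths of length zero. So $\dim\Pi'/[\Pi',\Pi']$ equals the number of simple modules. Both numbers are Morita invariant, and hence $\rad B\subset[B,B]$.
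\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The map $\delta_m$ is compatible with field extensions and with passing to the corner of $f$. In (2) we may therefore assume that $k=\bar k$ and $M=k(Q)$.

In both cases the cokernel of $\delta_m$ is spanned by the classes $[w]$ of the paths $w=a_1\cdots a_m$ from some $\tau x$ to $x$. Write $a_1=\sigma b$ with $b:y\to x$. Let $h$ send $b$ to $a_2\cdots a_m$ and the other arrows to zero. Evaluating $\delta_m(h)$ gives
\begin{equation}\label{eq:rot}
[a_1\cdots a_m]=\begin{cases}-[a_2\cdots a_m(\tau^{-1}a_1)],&\text{if }y\notin Q^i;\\0,&\text{if }y\in Q^i,\end{cases}
\end{equation}
where $\tau^{-1}a_1$ is the arrow $x\to\tau^{-1}y$. Applying \eqref{eq:rot} $m$ times replaces each vertex of $w$ by its inverse translate. Since $Q$ is finite, repeating this shows that $[w]=0$ unless all vertices of $w$ are $\tau$-periodic.

Let $P$ be a connected component of the full subquiver of periodic vertices, and suppose that it has an arrow. Riedtmann's structure theorem \cite{Rie} (see \cite{Die} for loops) gives $P=\ZZ\Delta/G$ for a tree $\Delta$ and a weakly admissible group $G$. The mesh algebra of $P$ over a field is a quotient of that of $\underline Q$, so it is finite dimensional by (A3). Hence all long paths vanish in the mesh category of $\ZZ\Delta$, and therefore in the preprojective algebra of $\Delta$. Thus $\Delta$ is a Dynkin diagram. The classes $[w]$ satisfy the mesh relations of $P$, because the remaining terms of the mesh relations of $Q$ pass through non-periodic vertices. We now show that they vanish.

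(i) Let $m=2$. Then $w$ lifts to a path $\tau v\to v'\to v$ in $\ZZ\Delta$. By \eqref{eq:rot}, its class depends up to sign only on the edge of $\Delta$ below this path. At each vertex of $\Delta$, a signed sum of the classes of the adjacent edges is zero. Removing the leaves of $\Delta$ one by one, we find that all classes vanish. This proves (1).

For general $m$, the path $w$ lifts to a path from $\tau v$ to $gv$ with $g\in G$. Fix $g$. For each path $w$ of length $m$ in $\ZZ\Delta$ which goes from $\tau v$ to $gv$ for some $v$, denote by $[w]$ the class of its image. Then
\begin{equation}\label{eq:rot2}
[a_1\cdots a_m]=-[a_2\cdots a_m(g\tau^{-1}a_1)]\quad\text{and}\quad[gw]=[w].
\end{equation}
Applying the first rule $m$ times gives $[\tau w]=(-1)^m[w]$. Choose a level function on $\ZZ\Delta$ which increases by one along each arrow. The automorphism $g$ raises all levels by $m-2$. Let $\rho$ be the automorphism of $\Delta$ induced by $g$.

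(ii) Let $m$ be even. Then $\rho$ preserves the two classes of the bipartition; we label them by a sign $\epsilon$. The class $[w]$ depends only on the image of $w$ in $\Pi$, and every path of length $m$ from $i$ to $\rho i$ is such an image. Put $\lambda(w)=\epsilon(i)[w]$ for these paths, and let $\lambda$ vanish on all other paths of $\Pi$. By \eqref{eq:rot2}, we have $\lambda(uw)=\lambda(w\rho(u))$ for all $u,w\in\Pi$. In $\Pi\rtimes\langle\rho\rangle$, where $\rho u=\rho(u)\rho$, put $\tr(w\rho)=\lambda(w)$, and put $\tr(w\rho^j)=0$ if $\rho^j\ne\rho$. This map vanishes on commutators. Lemma \ref{lem:trace} gives $\lambda=0$.

(iii) Let $m$ be odd. Then $\rho$ exchanges the two classes, so $\Delta=A_{2l}$ and $\rho$ is its reflection. By \eqref{eq:rot2}, we may assume that $w$ starts in one of the two middle rows of $\ZZ\Delta$. It then ends in the other. Let $w_j$ be the path of length $m$ which starts at level $j$ and stays in the middle rows. The mesh relations push the corners of $w$ towards the middle, so $[w]=\pm[w_j]$ for some $j$. By \eqref{eq:rot2}, we have $[w_{j+1}]=-[w_j]$ and $[w_{j+m-2}]=[w_j]$. Hence $2[w_j]=0$.
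\end{proof}

The following consequences hold in every characteristic.

\begin{corollary}\label{cor:scalars}
Let $Q$ be admissible.
\begin{itemize}
\item[(1)] Over a commutative ring $A$, relations $\sum_{a:y\to x}c_a(\sigma a)a$ with $c_a\in A^\times$ become unit multiples of the $m_x$ after rescaling the arrows.
\item[(2)] The group of graded automorphisms of $\bar k(Q)$ is $\mathbb T\rtimes\Aut(Q)$ for a torus $\mathbb T$.
\item[(3)] For a $k$-form $M$, we have $f(\breve R\otimes M_R)f\cong\breve R(Q)$, where $f$ is lifted to $\breve R\otimes D_R$. In particular, $M_R$ is free over $R$ in each degree.
\item[(4)] If $\Gamma$ is the Auslander order of a representation-finite $R$-order $\Lambda$, then $\gr\Gamma$ is a $k$-form of the Auslander-Reiten quiver of $\breve R\otimes\Lambda$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $Q_1'$ be the set of arrows ending at non-projective vertices. Theorem \ref{thm:rigid} (1) says that the map
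$$\ZZ^{Q_1}\oplus\ZZ^{Q_0\smallsetminus Q^p}\to\ZZ^{Q'_1},\qquad(u,v)\mapsto(u_{\sigma a}+u_a-v_x)_{a:y\to x}$$
is surjective, hence split. Tensoring with the group $A^\times$ gives (1). After tensoring with $\bar k^\times$, the kernel is a torus, and it is the group of graded automorphisms fixing the vertices. This gives (2). The corner in (3) has relations as in (1), with $c_a\equiv1$ modulo $\pi$. So (3) follows from (1) and Lemma \ref{lem:free}. Since $\gr(\breve R\otimes\Gamma)=\bar k\otimes\gr\Gamma$, statement (4) follows from (1), Lemma \ref{lem:crit} and Proposition \ref{pro:adm}.
\end{proof}

\section{Graded lattices}\label{s:graded}

In this section we show that the mesh algebra of an admissible quiver $Q$ is a graded Auslander order. Until the last statement, $k$ is algebraically closed. Put
$$M=k(Q),\qquad L=eMe,\qquad X_x=eMe_x.$$
We write $X\langle j\rangle$ for the shift of a graded module, so $X\langle j\rangle_i=X_{i+j}$. A \emph{lattice} is a graded $L$-module isomorphic to a finite direct sum of modules $X_x\langle j\rangle$.

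By (A3), the algebra $M/MeM$ is finite dimensional. The space $eM/L_{>0}eM$ is spanned by paths which meet $Q^p$ only at their source, and the long ones among them vanish in it. Hence lattices are finitely generated. We will often use the following consequence of the definition.
\begin{itemize}
\item[(F)] Up to isomorphism, only finitely many lattices can be generated by a given number of homogeneous elements with degrees in a given finite set.
\end{itemize}

\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[(1)] $M=\End_L(eM)$. In particular, $Z(M)\cong Z(L)$.
\item[(2)] Every graded submodule of a lattice is a lattice, and every non-zero lattice has infinite dimension.
\item[(3)] Neither $M$ nor $L$ has a non-zero finite dimensional graded left or right ideal.
\end{itemize}
\end{lemma}
\begin{proof}
Let $x\notin Q^p$ and let $N$ be a graded $M$-module. Computing with \eqref{eq:left} and \eqref{eq:right} gives, up to shifts,
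\begin{equation}\label{eq:exttor}
\Ext^j_M(S_x,N)=\Tor^M_{2-j}(S'_{\tau x},N).
\end{equation}

(1) A module annihilated by $e$ has a finite filtration by direct sums of shifts of such $S_x$. By \eqref{eq:exttor}, it is killed by $\Hom(-,M)$ and $\Ext^1(-,M)$. The kernel and cokernel of $M\to\Hom_L(eM,eM)$ are annihilated by $e$, so this map is split injective. Its target has no non-zero submodule annihilated by $e$, so it is bijective. The centres agree because $eM$ is a generator.

(2) Let $Y\subset eP$ be a graded submodule, where $P$ is a finitely generated graded projective $M$-module. Put $N=\{u\in P\mid eMu\subset Y\}$. Then $eN=Y$, and $P/N$ has no submodule $S_x$ with $x\notin Q^p$. By \eqref{eq:exttor}, $\Tor_2(S'_y,P/N)=0$ for $y\notin Q^i$, and \eqref{eq:right} gives the same for $y\in Q^i$. Hence $N$ is projective, so it is a direct sum of shifts of modules $Me_x$. By (A2), each summand is non-zero in all large degrees, while $\dim P_j$ is bounded. The sum is therefore finite, and $Y$ is a lattice. Each $X_x$ has infinite dimension because $Me_x=\Hom_L(eM,X_x)$ does.

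(3) For left ideals of $L$, use (2). A finite dimensional graded left ideal of $M$ is annihilated by $e$ by (2), so it is zero by the proof of (1). The opposite quiver gives the statement for right ideals of $M$. Finally, let $u$ be an element of highest degree in a finite dimensional graded right ideal of $L$. Then $uM_{>0}e=0$, so $uM_{>0}$ is a finitely generated module over $M/MeM$. Thus $uM$ has finite dimension and $u=0$.
\end{proof}

\begin{proposition}\label{pro:generic}
The ring $L$ is semiprime, and it is free of finite rank over $k[t]$ for some homogeneous central element $t$ of positive degree. We have
$$\cA:=L[t^{-1}]=\prod_{i=1}^s\End_{k[t_i^{\pm1}]}(V^i),$$
where the $V^i$ represent the graded simple $\cA$-modules up to shift, and $t_i$ has degree $d_i>0$. The inclusion $L\subset\cA$ is an equality in large degrees. The lattices are exactly the finitely generated graded $L$-submodules of graded $\cA$-modules.
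\end{proposition}
\begin{proof}
Let $N$ be a graded ideal with $N^2=0$. It is a lattice, so it is generated as a left module in degrees at most $d$, say. Choose $b$ such that the degrees of the minimal generators of each $X_x$ differ by at most $b$. For $j>d+b$, the lattice $N+L_{\ge j}$ has no minimal generators in degrees strictly between $d$ and $j$. It is therefore a sum $X\oplus X'$, with $X$ generated in degrees at most $d$ and $X'$ in degrees at least $j$. Here $X$ is generated by all elements of degree at most $d$, so $X=N$. Now $NX'\subset N\cap X'=0$, and hence $NL_{\ge j}=0$. Lemma \ref{lem:lattice} (3) gives $N=0$. So $L$ is semiprime.

The algebra $L$ is finitely generated because $L_{>0}$ is a lattice, and it has Gelfand-Kirillov dimension one by (A2). A finitely generated semiprime algebra of this dimension is a finite module over its centre \cite{SSW}. The centre is then a finitely generated graded algebra of dimension one. Hence $L$ is finite over $k[t]$ for some homogeneous central $t$ of positive degree. The $t$-torsion of a lattice has finite dimension, so it is zero. In particular, $L$ is free over $k[t]$ and agrees with $\cA$ in large degrees.

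The ring $\cA$ is semiprime and finite over $k[t^{\pm1}]$, hence graded semisimple. The graded endomorphism ring of $V^i$ is a graded division algebra which contains $t$ and has degree zero part $k$. It is therefore $k[t_i^{\pm1}]$. Finally, multiplication by a power of $t$ embeds any finitely generated graded $L$-submodule of an $\cA$-module in a finite sum of shifts of $L$, and Lemma \ref{lem:lattice} (2) applies.
\end{proof}

\begin{corollary}\label{cor:finite}
Let $k$ be perfect and $M$ a $k$-form of $Q$. Then $Z(M)$ is reduced, and $M$ is free of finite rank over $k[t]$ for some homogeneous central $t$ of positive degree.
\end{corollary}
\begin{proof}
We have $\bar k\otimes Z(M)\cong Z(\bar k(Q))$. By the above, $Z(M)$ is reduced and finitely generated of dimension one, and $M$ is finite over it. Choose $t$ such that $Z(M)$ is finite over $k[t]$. The $t$-torsion of $M$ vanishes by Lemma \ref{lem:lattice} (3).
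\end{proof}

\section{Centres of mesh algebras}\label{s:centre}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:centre}
Let $M$ be a $k$-form of an admissible quiver $Q$, and assume that $\chr k\ne2,3$. Then the reduction map $Z(M_R)\to Z(M)$ is surjective.
\end{theorem}

Centres are Morita invariant and commute with flat base change. By Corollary \ref{cor:scalars} (3), we may assume that $k=\bar k$ and $M_R=R(Q)$. In equal characteristic $R$ contains a copy of $k$, and there is nothing to prove. Otherwise $R$ contains the ring $W$ of Witt vectors of $k$, and it suffices to treat $R=W$. So let $p=\chr k\ge5$. We keep the notation of Section \ref{s:graded}.

\subsection{Consequences of representation-finiteness}

A \emph{point} is a pair $\xi=(v,i)\in Q^p\times\ZZ$. We call $i$ its degree and put $\xi+n=(v,i+n)$. For a graded module $X$, put $X_\xi=e_vX_i$. For $\eta=(w,j)$, the space $L(\xi,\eta)=e_wL_{j-i}e_v$ maps $X_\xi$ to $X_\eta$.

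A \emph{colour} is one of the graded simple modules $V^i\langle j\rangle$, with $j$ taken modulo $d_i$. Let $\cV$ be the finite set of colours. We say that $\xi$ \emph{has} the colour $V$ if $V_\xi\ne0$. By Proposition \ref{pro:generic},
\begin{equation}\label{eq:coords}
L(\xi,\eta)\subset\cA(\xi,\eta)=\bigoplus_{V\in\cV}\Hom_k(V_\xi,V_\eta).
\end{equation}
The next lemma is a graded relative of the conditions of Drozd and Roiter \cite{DR}.

\begin{lemma}\label{lem:three}
\begin{itemize}
\item[(1)] $\dim V_\xi\le1$ for all $V$ and $\xi$.
\item[(2)] A point has at most three colours.
\item[(3)] If $\eta$ has larger degree than $\xi$, then $L(\xi,\eta)$ has codimension at most one in $\cA(\xi,\eta)$.
\end{itemize}
\end{lemma}
\begin{proof}
An isomorphism of lattices extends to their localizations. In each case we use this to contradict (F).

(1) The automorphisms of $V$ are scalars, so different lines in $V_\xi$ generate non-isomorphic lattices.

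(2) Let $Y$ be the sum of four colours of $\xi$. Its automorphism group is the diagonal torus acting on $Y_\xi=k^4$. This torus has infinitely many orbits of general planes, distinguished by the cross-ratio. Planes in different orbits generate non-isomorphic lattices.

(3) Let $Y$ be the sum of the common colours of $\xi$ and $\eta$. Fix $u\in Y_\xi$ with no zero coordinate, so that $a\mapsto au$ is a bijection $\cA(\xi,\eta)\to Y_\eta$. For $u'\in Y_\eta$, the lattice $X=Lu+Lu'$ has $X_\xi=ku$ and $X_\eta=L(\xi,\eta)u+ku'$. An automorphism of $Y$ preserving $ku$ is a scalar, so different spaces $X_\eta$ give non-isomorphic lattices. There are infinitely many if the codimension is at least two.
\end{proof}

Two distinct points of colour $V$ are \emph{$V$-incomparable} if the $V$-components \eqref{eq:coords} of both $L(\xi,\eta)$ and $L(\eta,\xi)$ vanish. A \emph{string} of length $r\ge2$ is a sequence
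$$V_0,\ \xi_1,\ V_1,\ \dots,\ \xi_r,\ V_r$$
in which the points are distinct, $V_{j-1}$ and $V_j$ are different colours of $\xi_j$, and $\xi_j,\xi_{j+1}$ are $V_j$-incomparable. It is \emph{closed} if $V_0=V_r$ and $\xi_r,\xi_1$ are $V_0$-incomparable.

\begin{lemma}\label{lem:strings}
\begin{itemize}
\item[(1)] The lengths of strings are bounded.
\item[(2)] There is no closed string.
\item[(3)] In a string, $\xi_1$ and $\xi_r$ cannot both have three colours.
\end{itemize}
\end{lemma}
\begin{proof}
We build lattices from quiver representations, in the manner of \cite{GR,RR}. For a string, let $Y_j\subset V_j$ be generated by the components of $V_j$ at the one or two points next to it in the sequence. In case (2), replace $Y_0$ and $Y_r$ by the single lattice in $V_0$ generated at $\xi_1$ and $\xi_r$. In case (3), add two lattices, generated at $\xi_1$ and at $\xi_r$ in the third colours of these points.

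By incomparability, the top of each $Y_j$ has dimension one at each of its generating points and is zero elsewhere. Two members of the list with the same colour have no generating point in common. Let $\Sigma$ be the bipartite quiver with an arrow $\xi\to j$ whenever $\xi$ is a generating point of $Y_j$. In the three cases, its type is $A_{2r+1}$, $\wt A_{2r-1}$ and $\wt D_{2r+2}$.

Take a representation $(B_\xi\to C_j)$ of $\Sigma$ in which all maps are surjective and each $B_\xi\to\bigoplus_{\xi\to j}C_j$ is injective. The top of $Y=\bigoplus_jY_j\otimes_kC_j$ is $\bigoplus_\xi\bigoplus_{\xi\to j}C_j$. Let $X\subset Y$ be the preimage of $\bigoplus_\xi B_\xi$. The projection of $X$ to the part of $Y$ of any one colour is surjective, since it is surjective onto the top. So $Y$ is the direct sum of the projections of $X$ to the isotypic components of $X[t^{-1}]$.

It follows that a morphism $X\to X'$ between two such lattices extends to $Y\to Y'$. The endomorphisms of $Y_j$ are scalars, and the morphisms $Y_j\to Y_{j'}$ with $j\ne j'$ vanish on tops. Hence the induced map on tops is a morphism of representations. Isomorphisms induce isomorphisms, and non-trivial idempotents induce non-trivial idempotents.

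In case (1), the representation with all spaces $k$ and all maps the identity gives an indecomposable lattice whose localization has length $r+1$. Up to shift there are only finitely many indecomposable lattices, so $r$ is bounded. In cases (2) and (3), the general representations of minimal imaginary dimension vector satisfy our conditions and form infinitely many isomorphism classes. The corresponding lattices all lie between $L_{>0}Y$ and $Y$, which contradicts (F).
\end{proof}

\subsection{The equations of the centre}

Put $\wt M=W(Q)$ and $\wt L=e\wt Me$. These are $W$-free by Lemma \ref{lem:free}. A lattice $X=\bigoplus X_x\langle j\rangle$ lifts to $\wt X=\bigoplus e\wt Me_x\langle j\rangle$, and all homogeneous morphisms of lattices lift by Lemma \ref{lem:lattice} (1). In each degree, the reduction of $\End_{\wt L}(e\wt M)$ embeds in $\End_L(eM)=M$. Nakayama's lemma gives $\End_{\wt L}(e\wt M)=\wt M$, so $Z(\wt M)\cong Z(\wt L)$.

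Lift the lattice $V^i_{\ge0}$ and its endomorphism $t_i$, and then invert $t_i$. This gives a degreewise free lift $\wt V^i$ of $V^i$, and hence a lift $\wt V$ of every colour. By reduction modulo $p$, the map
$$\wt L\to\wt\cA:=\prod_i\End_{W[t_i^{\pm1}]}(\wt V^i)$$
is split injective in each degree and bijective in large degrees. Therefore
\begin{equation}\label{eq:centre}
Z(\wt L)=\wt L\cap\prod_iW[t_i^{\pm1}]\quad\text{and}\quad Z(L)=L\cap\prod_ik[t_i^{\pm1}].
\end{equation}
The decomposition \eqref{eq:coords} also holds over $W$, with summands of rank at most one. We call an element \emph{clean} if each of its components is zero or invertible.

\begin{lemma}\label{lem:clean}
Every $a\in L(\xi,\eta)$ has a clean lift in $\wt L(\xi,\eta)$.
\end{lemma}
\begin{proof}
Regard $a$ as a morphism $P_\eta\to P_\xi$ of the projective lattices generated at $\eta$ and $\xi$, and let $X$ be its image. Lift the two maps $P_\eta\to X\to P_\xi$ and compose them. The non-zero components of $a$ lift to invertible ones. Suppose that the $V$-component of $a$ is zero. Every morphism $X\to V$ extends to $P_\xi$, since $\cA$ is graded semisimple. So there is no non-zero morphism $X\to V$ of degree zero. By Nakayama's lemma there is none from $\wt X$ to $\wt V$, and the $V$-component of the lift is zero.
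\end{proof}

In degree zero, both centres are spanned by the idempotents of the connected components of $Q$. Fix $n>0$, and let $\cV^n$ be the set of colours with $V\langle n\rangle\cong V$. Each $V=V^i\langle j\rangle$ in $\cV^n$ has the automorphism $t_V=t_i^{n/d_i}$ of degree $n$. For $c\in W^{\cV^n}$ and a point $\xi$, let $c_\xi\in\wt\cA(\xi,\xi+n)$ have the components $c_Vt_V$ for $V\in\cV^n$ and zero otherwise. Put
$$\cN=\{c\in W^{\cV^n}\mid c_\xi\in\wt L(\xi,\xi+n)\text{ for all }\xi\},$$
and define $\cN_k$ in the same way over $k$. The shift $\langle1\rangle$ permutes $\cV^n$ and preserves $\cN$ and $\cN_k$. By \eqref{eq:centre}, its invariants in these modules are $Z(\wt L)_n$ and $Z(L)_n$.

By Lemma \ref{lem:three} (3), $\wt L(\xi,\xi+n)$ is the kernel of a linear form on $\wt\cA(\xi,\xi+n)$ which is zero or surjective. Each coefficient of this form is zero or a unit. Indeed, if a coefficient vanishes modulo $p$, then the corresponding coordinate vector lies in $L$, and it has a clean lift. Evaluating the form on $c_\xi$ gives a linear equation $\ell_\xi(c)=0$. These equations define $\cN$, and their reductions define $\cN_k$.

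We discard the zero equations and identify equations which differ by a unit factor. Then $\ell_{\xi+n}=\ell_\xi$. By Lemma \ref{lem:three} (2), an equation involves one, two or three unknowns $c_V$. Accordingly we call it a \emph{mark}, an \emph{edge} or a \emph{triangle}, and we say that it \emph{contains} the corresponding colours. For each edge or triangle $\ell$, choose a point $\xi$ with $\ell=\ell_\xi$.

For such a point, all common colours of $\xi$ and $\xi+n$ lie in $\cV^n$. Otherwise $\xi$ would have two colours $V,V\langle n\rangle$ outside $\cV^n$ and two inside. So every element of $\wt\cA(\xi,\xi+n)$ can be written as $\sum u_Vt_V$, with coordinates $u_V\in W$. We put $u_V=0$ if $\xi$ does not have the colour $V$.

Let $\ell_\xi$ and $\ell_\eta$ be distinct edges or triangles containing $V$. We call them \emph{separated at $V$} if $\xi$ and $\eta+jn$ are $V$-incomparable for some $j\in\ZZ$.

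\begin{lemma}\label{lem:close}
If $\ell_\xi$ and $\ell_\eta$ are not separated at $V$, then both contain a second colour $V'$, and their pairs of coefficients at $(V,V')$ are proportional over $W$.
\end{lemma}
\begin{proof}
We have $\xi\ne\eta+jn$ for all $j$, and distinct points of equal degree are incomparable. We may therefore assume that the degree of $\eta$ lies strictly between those of $\xi$ and $\xi+n$. By hypothesis and Lemma \ref{lem:clean}, there are clean elements
$$a\in\wt L(\xi,\eta)\quad\text{and}\quad b\in\wt L(\eta-n,\xi)=\wt L(\eta,\xi+n)$$
with invertible $V$-components. For any $a'\in\wt L(\xi,\eta)$, the products $ba'\in\wt L(\xi,\xi+n)$ and $a'b\in\wt L(\eta,\eta+n)$ have the same coordinates. This holds because all components have rank at most one and commute with the maps $t_{V'}$. The common coordinate vector is killed by both $\ell_\xi$ and $\ell_\eta$.

The vector of $ba$ is clean and has a unit at $V$, so it has two or three non-zero coordinates. If it has two, at $V$ and $V'$, the assertion follows. If it has three, then $\xi$ and $\eta$ have the same three colours, and $b$ is invertible on all of them. By Lemma \ref{lem:three} (3), the vectors of the elements $ba'$ span a submodule of $W^3$ of rank at least two. Hence $\ell_\xi$ and $\ell_\eta$ are proportional, a contradiction.
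\end{proof}

\begin{proposition}\label{pro:system}
We have $\cN/p\cN=\cN_k$. Moreover, $\cN$ is a direct sum of free modules of rank at most two which are permuted by the shift.
\end{proposition}
\begin{proof}
A \emph{chain} is a sequence $V_0,\ell_1,V_1,\dots,\ell_r,V_r$ with $r\ge2$, where the $\ell_j$ are distinct edges or triangles, $\ell_j$ contains the different colours $V_{j-1}$ and $V_j$, and $\ell_j,\ell_{j+1}$ are separated at $V_j$. It is \emph{closed} if $V_0=V_r$ and $\ell_r,\ell_1$ are separated at this colour.

Moving the chosen points successively by multiples of $n$ turns a chain into a string. On going once round a closed chain, we return to the first point moved by some $jn$. If $j=0$, we obtain a closed string. If $j\ne0$, repeating the chain gives strings of unbounded length. Thus Lemma \ref{lem:strings} has the following consequences.
\begin{itemize}
\item[(a)] There is no closed chain.
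\item[(b)] No chain begins and ends with a triangle.
\end{itemize}

\emph{Step 1: pairs of equations.} Consider two distinct edges or triangles, and apply Lemma \ref{lem:close}. If they share exactly one colour, they are separated at it. If they share exactly two, they are not separated at both by (a), so they are proportional on these two colours. In particular, two edges share at most one colour. Two triangles are not separated at any common colour by (b). So they cannot share exactly one colour. Nor can they share three, for they would be proportional on two different pairs and hence equal.

If both colours of an edge lie in a triangle, we subtract and replace the edge by the mark on the third colour of the triangle. This changes neither $\cN$ nor $\cN_k$. Afterwards an edge shares at most one colour with any other edge or triangle.

Join two colours if they lie in a common edge or triangle. The shift permutes the resulting connected components of $\cV^n$, and $\cN$ and $\cN_k$ are direct sums over them. Fix a component.

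\emph{Step 2: any two triangles in the component share two colours.} Suppose that two triangles are disjoint. Join them by a shortest sequence of edges and triangles in which neighbours share a colour. Non-neighbours in this sequence are disjoint. If it contains an edge, the part from the last triangle before that edge to the first triangle after it contradicts (b). Otherwise its first three members are triangles. The first and third each share two colours with the second, so they meet, which is again a contradiction.

\emph{Step 3: the edges.} By (a), the edges form a forest. Let $U$ be the set of colours of the component which lie in triangles. No path of edges joins two different colours of $U$. Indeed, if some triangle contains both ends, then it completes the path to a closed chain. If not, adding a triangle at each end contradicts (b).

If $U$ is empty, the component is a tree. Its edges express all unknowns as unit multiples of one of them, which is either free or killed by a mark. This proves the assertion for such a component. If $U$ is not empty, each tree contains exactly one colour of $U$. So the edges only express each remaining unknown as a unit multiple of an unknown in $U$.

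\emph{Step 4: the triangles.} Sets of size three which meet pairwise in two elements either all contain a common pair or all lie in a set of size four. We rescale the unknowns by units, using the proportionality from Step 1. In the first case the triangles become
$$c_1+c_2+c_j=0\qquad(j\ge3).$$
In the remaining case there are three or four triangles. Two of them become $c_1+c_2+c_3$ and $c_1+c_2+c_4$, and proportionality forces the others to be among $c_1+c_3+c_4$ and $c_2+c_3+c_4$.

In both cases we can eliminate all unknowns except $c_1$ and $c_2$. Up to units, the remaining equations, including the marks, belong to the list
$$c_1,\qquad c_2,\qquad c_1+c_2,\qquad c_1+2c_2,\qquad2c_1+c_2.$$
Any two of these forms have determinant $\pm1$, $\pm2$ or $\pm3$, which is a unit in $W$. Hence the module of solutions has rank at most two and commutes with reduction modulo $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centre}]
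We have to lift the shift invariants of $\cN/p\cN$ to invariants of $\cN$. It suffices to do this for one summand in Proposition \ref{pro:system} and its stabilizer. The stabilizer acts through a finite cyclic subgroup of $GL_r(W)$ with $r\le2$. The $p$-th cyclotomic polynomial is irreducible over $W$ and has degree at least four, so this subgroup has order prime to $p$. Averaging over it gives the required lifts.
\end{proof}

\section{Classification}\label{s:class}

In this section we prove the main theorem. For a $k$-form $M$ of an admissible quiver $Q$, let $\fJ=\prod_{n\ge1}(M_R)_n\subset\wh M_R$. Recall that a parameter is a central element $z\in\fJ$ with $\dim_k\wh M/\bar z\wh M<\infty$, and that
$$\Gamma(M,z)=\wh M_R/(\pi-z),\qquad\Lambda(M,z)=e\,\Gamma(M,z)\,e.$$
If $\chr k\ne2,3$, then parameters exist by Corollary \ref{cor:finite} and Theorem \ref{thm:centre}.

\begin{theorem}\label{thm:main}
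Assume that $\chr k\ne2,3,5$.
\begin{itemize}
\item[(1)] For each parameter $z$, the ring $\Lambda(M,z)$ is a basic representation-finite $R$-order. Its Auslander order is $\Gamma(M,z)$, and $\gr\Gamma(M,z)=M$. The Auslander-Reiten quiver of $\breve R\otimes\Lambda(M,z)$ is $Q$.
\item[(2)] Every basic representation-finite $R$-order is isomorphic to some $\Lambda(M,z)$.
\item[(3)] The $R$-orders $\Lambda(M,z)$ and $\Lambda(M,z')$ are isomorphic if and only if an $R$-algebra automorphism of $\wh M_R$ maps $(\pi-z)$ onto $(\pi-z')$.
\end{itemize}
\end{theorem}

\begin{example}\label{ex:node}
Let $Q$ be the quiver $X\rightleftarrows P\rightleftarrows Y$ with $Q^p=Q^i=\{P\}$, $\tau X=Y$ and $\tau Y=X$. It is the Auslander-Reiten quiver of a node. We have $eR(Q)e=R[x,y]/(xy)$, where $x$ and $y$ are the two cycles at $P$. For $R=\ZZ_p$, the parameter $z=x+y$ gives $\{(a,b)\in\ZZ_p^2\mid a\equiv b\bmod p\}$. The parameter $z=x-y^{p-1}$ gives $\ZZ_p[y]/(y^p+py)$, which is isomorphic to the group ring of the cyclic group of order $p$.
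\end{example}

\begin{lemma}\label{lem:quot}
Let $z\in\fJ$ be central and $\Gamma=\wh M_R/(\pi-z)$. Then $\Gamma$ is complete for its radical filtration and $\gr\Gamma=M$. It is an $R$-order if and only if $z$ is a parameter.
\end{lemma}
\begin{proof}
The lowest term of $\pi-z$ is $\pi$, which is a non-zero-divisor on $M_R$ by Corollary \ref{cor:scalars} (3). Hence $\pi-z$ is a non-zero-divisor, and
\begin{equation}\label{eq:strict}
(\pi-z)\wh M_R\cap\fJ^n=(\pi-z)\fJ^n.
\end{equation}
So the filtration induced on $\Gamma$ is complete and separated, with graded ring $M_R/\pi M_R=M$. In particular, the image of $\fJ$ is the radical.

We have $\Gamma/\pi\Gamma=\wh M/\bar z\wh M$, so $z$ is a parameter if $\Gamma$ is an order. Conversely, let $z$ be a parameter. By Corollary \ref{cor:finite}, $\wh M$ is free of finite rank over $k[[t]]$, so $\bar z$ is a non-zero-divisor. If $\pi u=(\pi-z)v$, then $\bar z\bar v=0$. Thus $v=\pi v'$ and $u=(\pi-z)v'$, which shows that $\Gamma$ is torsion free. The ideal $\pi\Gamma$ lies between $\rad\Gamma$ and one of its powers. So $\Gamma$ is $\pi$-adically complete, and hence finite over $R$.
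\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Put $\Gamma=\Gamma(M,z)$ and $\Lambda=e\Gamma e$. By Lemma \ref{lem:quot}, these are basic $R$-orders and $\gr\Gamma=M$. We have to show that $\End_\Lambda(e\Gamma)=\Gamma$ and $\CM\Lambda=\add e\Gamma$. By faithful flatness and Lemma \ref{lem:crit}, both statements may be checked over $\breve R$, and we may then pass to the corner of $f$. By Corollary \ref{cor:scalars} (3), we may thus assume that $k=\bar k$ and $M_R=R(Q)$.

The mesh relations hold in $\Gamma$, so we can form the complexes \eqref{eq:left} and \eqref{eq:right} over $\Gamma$. They are exact because their associated graded complexes are. The ring $\Gamma/\Gamma e\Gamma$ has finite length, since its graded ring is a quotient of $M/MeM$. The proof of Lemma \ref{lem:lattice} (1) now gives $\End_\Lambda(e\Gamma)=\Gamma$.

Let $u_x:e\Gamma e_x\to\bigoplus_{x\to y}e\Gamma e_y$ be given by the arrows. For $x\notin Q^i$, its cokernel is $e\Gamma e_{\tau^{-1}x}$ by \eqref{eq:left}. For $x\in Q^i$, it becomes invertible over $K$ by \eqref{eq:right}, so its cokernel is torsion. Hence $u=\bigoplus_xu_x$ satisfies Lemma \ref{lem:crit} (b), and $\CM\Lambda=\add e\Gamma$. The resolutions \eqref{eq:left} show that the Auslander-Reiten quiver is $Q$.

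(2) Let $\Gamma$ be the Auslander order of a basic representation-finite order $\Lambda$. By Corollary \ref{cor:scalars} (4), $M=\gr\Gamma$ is a form of an admissible quiver. Put $J=\rad\Gamma$. Since $D_R$ is separable, the map $D_R\to D=\Gamma/J$ lifts to $\Gamma$. Since $E_R$ is projective, the map $E_R\to E=J/J^2$ lifts to a bimodule map $E_R\to J$. We obtain a homomorphism $\psi:\mathsf T_{D_R}(E_R)\to\Gamma$ with $\psi(I_R)\subset J^3$.

Suppose that $\psi(I_R)\subset J^m$ with $m\ge3$. As $\pi\in J$, there is an induced map $I\to M_m$. By Theorem \ref{thm:rigid} it equals $\delta_m(h)$ for some $h$. Lift $h$ to a bimodule map $E_R\to J^{m-1}$ and subtract it from $\psi|_{E_R}$. Since $2m-2\ge m+1$, the new homomorphism maps $I_R$ into $J^{m+1}$. These corrections converge. The limit induces a homomorphism
$$\psi:\wh M_R\to\Gamma$$
whose associated graded map is the reduction $M_R\to M$. In particular, $\psi$ is surjective, and so it maps central elements to central elements.

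We now expand $\pi$, which is a central element of $J$. Suppose that we have found $z_j\in Z(M_R)_j$ for $1\le j<n$ with
$$\pi-\psi(z_1+\dots+z_{n-1})\in J^n.$$
This element is central in $\Gamma$, so its class in $M_n$ is central in $M$. By Theorem \ref{thm:centre}, the class lifts to some $z_n\in Z(M_R)_n$, and the induction continues. The series $z=\sum_nz_n$ is central and $\psi(z)=\pi$. By Lemma \ref{lem:quot}, the induced map $\wh M_R/(\pi-z)\to\Gamma$ is bijective on graded rings, hence bijective, and $z$ is a parameter. The idempotent $\psi(e)$ belongs to the projective lattices, as one sees over $\breve R$. Hence $\Lambda\cong\Lambda(M,z)$.

(3) Two basic representation-finite orders are isomorphic if and only if their Auslander orders are. So it suffices to lift an isomorphism $\alpha:\Gamma(M,z)\to\Gamma(M,z')$ to an automorphism of $\wh M_R$. Put $q=\pi-z'$. The ring $\wh M_R$ is $q$-adically complete. As in (2), the map $\mathsf T_{D_R}(E_R)\to\Gamma(M,z')$ given by $\alpha$ lifts to a homomorphism $\psi$ to $\wh M_R$ with $\psi(E_R)\subset\fJ$. By \eqref{eq:strict}, $\psi(I_R)\subset q\fJ^2$.

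Regard $\fJ$ as a $D_R$-bimodule through $\psi$, and consider
$$\delta_\psi:\Hom(E_R,\fJ)\to\Hom(I_R,\fJ^2),\qquad h\mapsto(h\otimes\psi+\psi\otimes h)|_{I_R}.$$
Its graded pieces reduce modulo $\pi$ to the maps $\delta_m$ for $m\ge2$, transported by the automorphism $\gr\alpha$ of $M$. So $\delta_\psi$ is surjective, by Theorem \ref{thm:rigid}, Nakayama's lemma and completeness.

Suppose that $\psi(I_R)\subset q^j\fJ^2$ with $j\ge1$. Then $\psi|_{I_R}=q^j\delta_\psi(h)$ for some $h$. Subtracting $q^jh$ from $\psi|_{E_R}$ gives a new lift which maps $I_R$ into $q^{2j}\fJ^2$. In the limit we obtain an endomorphism of $\wh M_R$ which preserves $\fJ$ and lifts $\alpha$. Its associated graded map reduces to $\gr\alpha$ modulo $\pi$, so it is an automorphism.
\end{proof}

\section{Special base rings}

In this section we make the data explicit for the two classical kinds of base rings and compare different base rings. Except in the last example, we assume that $\chr k\ne2,3,5$.

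Let $k$ be finite and let $\varphi$ be an automorphism of an admissible quiver $Q$. Let $R'$ be the unramified extension of $R$ whose degree is the order of $\varphi$. Consider the automorphism of $R'(Q)$ which acts by Frobenius on $R'$ and by $\varphi$ on paths, and denote its fixed ring by $R(Q,\varphi)$. By Galois descent, its reduction $k(Q,\varphi)$ is a $k$-form of $Q$, and $R(Q,\varphi)$ may be taken as its lift.

\begin{theorem}\label{thm:finite}
Let $k$ be finite. The basic representation-finite $R$-orders are exactly the rings
$$e\bigl(\wh{R(Q,\varphi)}/(\pi-z)\bigr)e,$$
where $Q$ is admissible, $\varphi\in\Aut(Q)$ and $z$ is a parameter. The order determines $(Q,\varphi)$ up to isomorphism, and the ideal $(\pi-z)$ up to automorphisms of $\wh{R(Q,\varphi)}$.
\end{theorem}
\begin{proof}
Finite division rings are commutative, so every $k$-form $M$ of $Q$ satisfies $\bar k\otimes M\cong\bar k(Q)$. By Corollary \ref{cor:scalars} (2), the forms are classified by $H^1(k,\mathbb T\rtimes\Aut(Q))$. As $\mathbb T$ is connected, Lang's theorem identifies this set with $H^1(k,\Aut(Q))$, the set of conjugacy classes of $\Aut(Q)$. Now apply Theorem \ref{thm:main}.
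\end{proof}

\begin{example}
Let $Q$ be an oriented cycle with $l$ vertices, all projective and injective. Let $z$ be the sum of the $l$ paths of length $l$. For $\varphi=1$ we obtain the basic hereditary order in the algebra of $l\times l$ matrices over $K$. The rotations $\varphi$ of order $l$ give the maximal orders in the central division algebras of index $l$. In Example \ref{ex:node}, exchanging $X$ and $Y$ and taking $z=x+y$ gives $R+\pi R'$, where $R'$ is the unramified quadratic extension.
\end{example}

\begin{theorem}\label{thm:equal}
Let $R=k[[\pi]]$. Every Auslander order $\Gamma$ is isomorphic, as a $k$-algebra, to the completion of $\gr\Gamma$. The map $M\mapsto e\wh Me$ is a bijection from the isomorphism classes of $k$-forms of admissible quivers to the $k$-algebra isomorphism classes of basic representation-finite $R$-orders. If $k$ is algebraically closed, then $M=k(Q)$ for the Auslander-Reiten quiver $Q$.
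\end{theorem}
\begin{proof}
Take $M_R=R\otimes_kM$. By Lemma \ref{lem:quot}, the map $\wh M\to\Gamma(M,z)$ is bijective on graded rings, hence bijective. So Theorem \ref{thm:main} gives everything except injectivity. The Cohen-Macaulay modules are the finitely generated modules with zero socle. Hence the $k$-algebra $\Lambda$ determines $\Gamma$, and thus $M=\gr\Gamma$.
\end{proof}

The next corollary passes between equal and mixed characteristic, for instance between $\mathbb F_p[[\pi]]$ and $\ZZ_p$.

\begin{corollary}
Let $R_1$ and $R_2$ be complete discrete valuation rings with residue field $k$ and prime elements $\pi_1$ and $\pi_2$. For every basic representation-finite $R_1$-order $\Lambda_1$ there is a basic representation-finite $R_2$-order $\Lambda_2$ with $\Lambda_1/\pi_1\Lambda_1\cong\Lambda_2/\pi_2\Lambda_2$. It can be chosen so that the Auslander orders satisfy $\Gamma_1/\pi_1\Gamma_1\cong\Gamma_2/\pi_2\Gamma_2$ and $\gr\Gamma_1\cong\gr\Gamma_2$.
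\end{corollary}
\begin{proof}
Write $\Lambda_1=\Lambda(M,z_1)$. By Theorem \ref{thm:centre}, $\bar z_1$ lifts to a parameter $z_2$ over $R_2$. Put $\Lambda_2=\Lambda(M,z_2)$. Both Auslander orders reduce to $\wh M/\bar z_1\wh M$.
\end{proof}

For orders in central simple algebras, the parameter reduces to a unit of $R$.

\begin{corollary}
Suppose that $\Lambda(M,z)$ has centre $R$. Then $Z(M_R)=R[t]$ for a homogeneous element $t$, say of degree $d$, and $(\pi-z)=(t-v\pi)$ for some $v\in R^\times$. The isomorphism class of the order depends only on $M$ and on the class of $v$ modulo $d$-th powers.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:centre}, $Z(M)$ is spanned by the leading terms of the elements of $Z(\Gamma(M,z))=R$. Since $Z(M)$ is reduced, it is the polynomial ring in the leading term of $\pi$. Lifting this term to $t$ gives $Z(M_R)=R[t]$. Then $z$ is a power series in $t$ whose linear coefficient is a unit, and Weierstrass preparation gives $v$. For $\lambda\in R^\times$, multiplying degree $j$ by $\lambda^j$ is an automorphism of $\wh M_R$ which multiplies $t$ by $\lambda^d$.
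\end{proof}

Finally, the hypothesis on the characteristic cannot be dropped. The following rings are among the simple curve singularities of Greuel and Kr\"oning \cite{GKr}.

\begin{example}\label{ex:bad}
Let $k$ be algebraically closed of characteristic $p$, and consider these subrings of $k[[s]]$.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$p$&$2$&$3$&$5$\\
\hline
$\Lambda$&$k[[s^2+s^3,s^5]]$&$k[[s^3+s^4,s^5]]$&$k[[s^3,s^5+s^7]]$\\
\hline
value semigroup&$\langle2,5\rangle$&$\langle3,5\rangle$&$\langle3,5\rangle$\\
\hline
\end{tabular}
\end{center}
In each case $k[[s]]$ is generated by at most three elements over $\Lambda$, and the radical of the module $k[[s]]/\Lambda$ is cyclic. So $\Lambda$ is representation-finite by \cite{DR,GR}. If Theorem \ref{thm:main} held, then $\Lambda$ would be the completion of a positively graded domain, and hence a completed semigroup ring in some prime element $u$ of $k[[s]]$. It would then contain $u^p$. But every element of $\Lambda$ of valuation $p$ has a non-zero term $s^3$, $s^4$ or $s^7$ respectively, and so it is not a $p$-th power.
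\end{example}

\begin{thebibliography}{99}

\bibitem{Aus} M. Auslander, \emph{Isolated singularities and existence of almost split sequences}, Representation theory II, Lecture Notes in Math. 1178, Springer, 1986, 194--242.

\bibitem{BGRS} R. Bautista, P. Gabriel, A. V. Roiter and L. Salmer\'on, \emph{Representation-finite algebras and multiplicative bases}, Invent. Math. 81 (1985), 217--285.

\bibitem{BES} J. Bia{\l}kowski, K. Erdmann and A. Skowro\'nski, \emph{Deformed preprojective algebras of generalized Dynkin type}, Trans. Amer. Math. Soc. 359 (2007), 2625--2650.

\bibitem{BG} K. Bongartz and P. Gabriel, \emph{Covering spaces in representation theory}, Invent. Math. 65 (1982), 331--378.

\bibitem{Buc} R.-O. Buchweitz, \emph{Finite representation type and periodic Hochschild (co-)homology}, Contemp. Math. 229 (1998), 81--109.

\bibitem{Dem} L. Demonet, \emph{Skew group algebras of path algebras and preprojective algebras}, J. Algebra 323 (2010), 1052--1059; arXiv:0902.1390.

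\bibitem{Die} E. Dieterich, \emph{The Auslander-Reiten quiver of an isolated singularity}, Lecture Notes in Math. 1273, Springer, 1987, 244--264.

\bibitem{DK} Yu. A. Drozd and V. V. Kirichenko, \emph{Primary orders with a finite number of indecomposable representations}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 715--736.

\bibitem{DR} Yu. A. Drozd and A. V. Roiter, \emph{Commutative rings with a finite number of indecomposable integral representations}, Izv. Akad. Nauk SSSR Ser. Mat. 31 (1967), 783--798.

\bibitem{GR} E. L. Green and I. Reiner, \emph{Integral representations and diagrams}, Michigan Math. J. 25 (1978), 53--84.

\bibitem{GKn} G.-M. Greuel and H. Kn\"orrer, \emph{Einfache Kurvensingularit\"aten und torsionsfreie Moduln}, Math. Ann. 270 (1985), 417--425.

\bibitem{GKr} G.-M. Greuel and H. Kr\"oning, \emph{Simple singularities in positive characteristic}, Math. Z. 203 (1990), 339--354.

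\bibitem{HN} H. Hijikata and K. Nishida, \emph{Primary orders of finite representation type}, J. Algebra 192 (1997), 592--640.

\bibitem{IT} K. Igusa and G. Todorov, \emph{Radical layers of representable functors}, J. Algebra 89 (1984), 105--147.

\bibitem{I1} O. Iyama, \emph{$\tau$-categories I: Ladders}, Algebr. Represent. Theory 8 (2005), 297--321.

\bibitem{I3} O. Iyama, \emph{$\tau$-categories III: Auslander orders and Auslander-Reiten quivers}, Algebr. Represent. Theory 8 (2005), 601--619.

\bibitem{Jac} H. Jacobinski, \emph{Sur les ordres commutatifs avec un nombre fini de r\'eseaux ind\'ecomposables}, Acta Math. 118 (1967), 1--31.

\bibitem{Luo} X. Luo, \emph{$0$-Calabi-Yau configurations and finite Auslander-Reiten quivers of Gorenstein orders}, arXiv:1406.0337.

\bibitem{MOV} A. Malkin, V. Ostrik and M. Vybornov, \emph{Quiver varieties and Lusztig's algebra}, Adv. Math. 203 (2006), 514--536; arXiv:math/0403222.

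\bibitem{Rie} C. Riedtmann, \emph{Algebren, Darstellungsk\"ocher, \"Uberlagerungen und zur\"uck}, Comment. Math. Helv. 55 (1980), 199--224.

\bibitem{RR} C. M. Ringel and K. W. Roggenkamp, \emph{Diagrammatic methods in the representation theory of orders}, J. Algebra 60 (1979), 11--42.

\bibitem{Rum} W. Rump, \emph{Categories of lattices, and their global structure in terms of almost split sequences}, Algebra Discrete Math. (2004), no.~1, 87--111.

\bibitem{SSW} L. W. Small, J. T. Stafford and R. B. Warfield, \emph{Affine algebras of Gelfand-Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. 97 (1985), 407--414.

\bibitem{Wie} A. Wiedemann, \emph{Die Auslander-Reiten K\"ocher der gitterendlichen Gorensteinordnungen}, Bayreuth. Math. Schr. 23 (1987), 1--134.

\bibitem{ZK} A. G. Zavadskij and V. V. Kirichenko, \emph{Semimaximal rings of finite type}, Mat. Sb. 103 (1977), 323--345.

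\end{thebibliography}

\end{document}
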